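# Beilinson's subspace has the predicted rank for every strongly modular abelian variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brunault proved the weak Beilinson conjecture at all integers $n\ge2$ for abelian varieties over number fields whose $L$-function is a product of $L$-functions of weight 2 newforms without complex multiplication. We remove the hypothesis on complex multiplication and strengthen the conclusion. The subspace of motivic cohomology generated by all Beilinson elements, of all levels and transported by all correspondences, has exactly the predicted dimension, and the regulator is injective on it. This is new already for modular curves. The proof rests on a three-term relation between products of Eisenstein symbols of arbitrary weight.

## 1. Introduction

Fix an integer $n\ge2$, and write $H^i(X,m)$ for motivic cohomology with coefficients $\mathbb Q(m)$. Let $A$ be an abelian variety over a number field $F$, regarded as a $\mathbb Q$-scheme. Beilinson's regulator is a map
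$$r:H^2(h^1(A),n)\longrightarrow H_B(A)\otimes\mathbb R,\qquad H_B(A)=H^1(A(\mathbb C),\mathbb Q(n-1))^+ .$$
Beilinson conjectured that $r\otimes\mathbb R$ is an isomorphism on the subspace of integral classes, with determinant given by the leading term of $L(A/F,s)$ at $s=2-n$. By the functional equation, this is also a prediction for $L(A/F,n)$. The *weak* conjecture asks only for some integral subspace with the predicted image under $r$.

Call $A$ *strongly modular* if $L(A/F,s)$ is a product of $L$-functions of weight 2 newforms.

### Known results

For each modular curve $X_K$, Beilinson [Be] constructed a subspace $\mathcal B_n(X_K)\subset H^2(X_K,n)$. It is obtained by multiplying two Eisenstein symbols (two modular units if $n=2$) at arbitrarily high level and taking traces; see §2.3. He showed that $r(\mathcal B_n(X_K))$ is as predicted. Integrality for $n=2$ is due to Schappacher and Scholl [SS].

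Deninger [De] proved the weak conjecture for Hecke characters of imaginary quadratic fields. Brunault [Br1] proved it, equivariantly, for strongly modular $A$ whose newforms have no complex multiplication. He later showed that all homomorphisms between modular Jacobians come from Hecke correspondences [Br2].

These results describe only the image of the regulator, and do not show that $\mathcal B_n(X_K)$ is finite-dimensional. One can always choose a smaller subspace on which $r$ is injective, but the conjecture predicts injectivity on the whole space.

Harris and Scholl [HS] computed the dimensions of the analogous subspaces for a product of two modular curves, using uniqueness of trilinear forms. For a single curve one needs relations between the elements. For $n=2$, Manin relations between symbols of Siegel units are known [Go, Br3, SV, BPPS, Xu]. For Eisenstein symbols, such relations are stated as an expectation in [Xu, §3.2]. To my knowledge, the dimension of $\mathcal B_n(X_K)$ had not been determined for any $n$.

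### New results

**Theorem A.** *For every modular curve $X_K$ and every $n\ge2$, the regulator induces an isomorphism*
$$\mathcal B_n(X_K)\otimes\mathbb R\xrightarrow{\ \sim\ }H^1(X_K(\mathbb C),\mathbb R(n-1))^+ .$$

For any $A/F$, let $\mathcal B_n(A)\subset H^2(h^1(A),n)$ be the sum of the images of the $\mathcal B_n(X_K)$, over all $K$ and all morphisms $h^1(X_K)\to h^1(A)$ of Chow motives over $\mathbb Q$.

Let $D=\operatorname{End}_{\mathbb Q}(\operatorname{Res}_{F/\mathbb Q}A)\otimes\mathbb Q$, with centre $Z$, and fix $\overline{\mathbb Q}_\ell\cong\mathbb C$. For $\iota:Z\to\mathbb C$, the $\iota$-eigenspace in the étale $H^1$ of $\operatorname{Res}_{F/\mathbb Q}A$ is a multiple of an irreducible Galois representation $V_\iota$ [Fa]. If $A$ is strongly modular, then $L(V_\iota,s)=L(f_\iota,s)$ for a newform $f_\iota$. The leading term of the equivariant $L$-function of the dual motive is then
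$$\mathcal L_n(A)=\bigl(L'(\bar f_\iota,2-n)\bigr)_\iota\in(Z\otimes\mathbb R)^\times .$$

**Theorem B.** *Let $A$ be any abelian variety over a number field $F$, and let $n\geq 2$.*

1. *The space $\mathcal B_n(A)$ consists of integral classes, and $r:\mathcal B_n(A)\otimes\mathbb R\to H_B(A)\otimes\mathbb R$ is injective.*
2. *This map is an isomorphism if and only if $A$ is strongly modular. Complex multiplication is allowed.*
3. *In that case $\dim\mathcal B_n(A)=[F:\mathbb Q]\dim A=\operatorname{ord}_{s=2-n}L(A/F,s)$, and*
$$r(\mathcal B_n(A))=\mathcal L_n(A)\cdot H_B(A).$$

In (3), $H_B(A)$ has reduced rank one over $D$, so the formula is the $D$-equivariant leading term formula of Burns and Flach, as formulated in [Br1, §1.3]. Since $D\supset\operatorname{End}_F(A)$, Theorem B contains the main theorem of [Br1]. Removing the CM hypothesis is the easy part. The main new statement is the injectivity.

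For example, if $A$ is an elliptic curve over $\mathbb Q$, all Beilinson elements obtained from all modular parametrisations span a single line in $K_{2n-2}(A)\otimes\mathbb Q$.

We do not prove that $\mathcal B_n(A)$ exhausts the integral motivic cohomology. For strongly modular $A$, Theorem B shows that this is all that remains of Beilinson's conjecture.

### Method

In §3 we attach "moments" to trace-invariant classes on open subsets of powers of an elliptic curve, and show that Eisenstein symbols are moments of theta functions. This is an elementary version of the logarithm sheaf formalism [BL]. The use of trace invariance follows [Be, KR, SV].

In §4 we take moments of a $K_2$-version of Fay's identity and obtain a three-term relation in every weight. In §5 we combine it with the local theory of Schwartz functions on $2\times2$ matrices, familiar from Godement–Jacquet theory. This bounds multiplicities in Beilinson's subspace by multiplicities in modular symbols.

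## 2. Eisenstein symbols and Beilinson's subspace

### 2.1. Conventions

Let $E$ be an elliptic curve over a connected smooth quasi-projective $\mathbb Q$-scheme $S$. Products are over $S$, and $\varpi$ denotes structure morphisms. We freely replace $S$ by a finite étale cover, so that the finitely many torsion points under discussion are sections. Pull-back to such a cover is injective on motivic cohomology.

Write $H(X)$ for the sum of all higher Chow groups of $X$, tensored with $\mathbb C$. For smooth $X$ this is $\bigoplus_{i,m} H^i(X,m)_{\mathbb C}$. We use proper push-forward, base change and localization [Bl]. Units are written additively, and $\{f_0,\dots,f_k\}$ is their cup product.

For $B=E^d$, Deninger and Murre [DM] give a decomposition $H(B)=\bigoplus_{w=0}^{2d}H(B)^{(w)}$, where $[a]_*=a^w$ on the *weight $w$* part for every integer $a$. It has the following consequences.

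**(W1)** The map $\varpi_*$ is an isomorphism $H(B)^{(0)}\to H(S)$ and kills the other weights. (Take $a=0$.)

**(W2)** Translation $t$ by a torsion section acts trivially on $H(B)$. Indeed $[a]_*t_*=[a]_*$ for some $a\neq0$, and $[a]_*$ is invertible.

**(W3)** Let $H(B_1\times\dots\times B_m)^{\mathbf 1}$ be the part of weight one in each factor. On it, push-forward by a product of homomorphisms $\nu_j:B_j\to B_j'$ is additive in each $\nu_j$. Indeed, by (W1) the weight one part of $H(B'\times B')$ comes from the two axes, so $\mathrm{sum}_*=\mathrm{pr}_{1*}+\mathrm{pr}_{2*}$ there.

**Lemma 2.1.** *Let a finite group $\Gamma$ act on $X$, and let $\epsilon:\Gamma\to\{\pm1\}$ be a character. Let $Z\subset X$ be closed and stable, and suppose that each geometric point of $Z$ is fixed by some $\gamma$ with $\epsilon(\gamma)=-1$. Then $H(X)\to H(X\setminus Z)$ is an isomorphism on $\epsilon$-eigenspaces.*

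*Proof.* Stratify $Z$ by the conjugacy class of the stabiliser. Each stratum is a disjoint union of pieces permuted by $\Gamma$, and each piece is fixed pointwise by an element with $\epsilon=-1$. So the $\epsilon$-eigenspace of each stratum vanishes. Apply localization. ∎

### 2.2. Eisenstein symbols

A *divisor* will mean a finitely supported complex function $\beta$ on the torsion sections of $E$, with sum zero. Suppose that $\beta$ is supported on a finite subgroup $P$. By (W2) it is principal. So there is a unique $f_\beta\in\mathcal O(E\setminus P)^\times\otimes\mathbb C$ with divisor $\beta$ whose translates by $P$ sum to zero.

The function $f_\beta$ is independent of $P$, and its formation commutes with translations and with pull-back by isogenies. In particular, if $\chi\ne1$ is a character of $P$, extended by zero, then $f_\chi(y+t)=\chi(t)f_\chi(y)$ for $t\in P$.

Let $k\ge1$. The group $(P\rtimes\{\pm1\})^k\rtimes\mathfrak S_k$ acts on $E^k$. Let $\epsilon$ be the character which is trivial on $P^k$, the product on $\{\pm1\}^k$, and the sign on $\mathfrak S_k$. Let $\Pi_P$ be its projector. By Lemma 2.1, removing the loci $y_i\in P$ and $y_i\pm y_j\in P$ does not change the $\epsilon$-eigenspace. By (W2), this eigenspace is the alternating part of $H(E^k)^{\mathbf 1}$.

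Beilinson's Eisenstein symbol [Be, DS] is, up to a rational normalising factor, the linear map $\mathrm{Eis}^k$ from divisors to $H^{k+1}(E^k,k+1)_{\mathbb C}$ determined by
$$\mathrm{Eis}^k(\beta_0*\dots*\beta_k)=\Pi_P\{f_{\beta_0}(y_1),f_{\beta_1}(y_2-y_1),\dots,f_{\beta_{k-1}}(y_k-y_{k-1}),f_{\beta_k}(-y_k)\},\tag{2.1}$$
where $*$ is convolution. This is well defined because, on tuples of characters of $P$, the right side vanishes unless all the characters are equal. It is independent of $P$ by (W2), and it is rational on rational divisors.

For $k=0$ and $\beta(0)=0$, put $\mathrm{Eis}^0(\beta)=f_\beta(0)$.

For an isogeny $\psi:E\to E'$ and an integer $a\ne0$, the definitions give
$$\psi^*\mathrm{Eis}^k(\beta)=(\deg\psi)^k\,\mathrm{Eis}^k(\beta\circ\psi),\qquad \mathrm{Eis}^k(\beta\circ[a])=a^{-k}\,\mathrm{Eis}^k(\beta).\tag{2.2}$$

From now on $k=n-2$. The *Beilinson elements* are
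$$\xi_E(\beta,\beta')=\varpi_*\bigl(\mathrm{Eis}^k(\beta)\cup\mathrm{Eis}^k(\beta')\bigr)\in H^2(S,n)_{\mathbb C}.$$
Graded commutativity and (2.2) give
$$\xi_E(\beta',\beta)=(-1)^{k+1}\xi_E(\beta,\beta'),\qquad\xi_E(\beta\circ\psi,\beta'\circ\psi)=(\deg\psi)^{-k}\xi_{E'}(\beta,\beta').\tag{2.3}$$

### 2.3. Beilinson's subspace

Let $G=\mathrm{GL}_2(\mathbb A_f)$. For a compact open subgroup $K\subset G$, let $Y_K\subset X_K$ be the open and complete modular curves over $\mathbb Q$. Let $J_K$ be the Weil restriction to $\mathbb Q$ of the Jacobian of $X_K$ over its field of constants, so that $h^1(X_K)\cong h^1(J_K)$ [Sc1].

Write $H^2(Y,n)$, $H^2(X,n)$ and $\mathcal O(Y)^\times$ for the direct limits over $K$. The holomorphic differentials on the tower form a multiplicity-free sum of irreducible representations of $G$, which we call *cuspidal*.

**Lemma 2.2.**

(a) *We have $H^2(X_K,n)=H^2(h^1(X_K),n)$, and $H^2(X,n)_{\mathbb C}$ is a direct sum of cuspidal representations.*

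(b) *The map $H^2(X,n)\to H^2(Y,n)$ is injective. It has a $G$-equivariant retraction $\mathrm{pr}$ with kernel $H^1(\mathbb Q^{\rm ab},n-1)\cup\mathcal O(Y)^\times$.*

*Proof.* For a number field $F'$ we have $H^2(F',n)=H^0(F',n-1)=0$ by Borel's theorem. This gives the first assertion of (a). The algebra $\operatorname{End}(h^1(X_K))$ acts faithfully on differentials. So the Hecke algebra acts on $H^2(X_K,n)=H^2(X,n)^K$ through its semisimple image on differentials. This proves (a).

For (b), work at full level $N\ge 3$, where the cusps are rational over the field of constants $F'$. Localization and reciprocity give an exact sequence
$$0\to H^2(X_K,n)\to H^2(Y_K,n)\to H^1(F',n-1)\otimes\mathrm{Div}^0(\text{cusps}).$$
By the Manin–Drinfeld theorem, the last group is $H^1(F',n-1)\otimes(\mathcal O(Y_K)^\times/F'^\times)$. Since $H^2(F',n)=0$, cup product splits the last map. The resulting complement is $G$-stable in the limit. ∎

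For $n\ge3$, let $\mathcal Q_n\subset H^2(Y,n)$ be the span of all $\xi_E(\beta,\beta')$, where $E$ is the universal elliptic curve and $\beta,\beta'$ are rational divisors. For $n=2$, let $\mathcal Q_2$ be the span of all $\{u,v\}$ with $u,v\in\mathcal O(Y)^\times$. Put
$$\mathcal B_n=\mathcal Q_n\cap H^2(X,n),\qquad\mathcal B_n(X_K)=\mathcal B_n^K .$$
Thus $\mathcal B_n(X_K)$ contains the traces from all higher levels. We use the following known result.

**Theorem 2.3** (Beilinson [Be, Theorem 1.3 and its proof]; see also [DS, §5] and [SS, Theorem 1.1.2]). *The space $\mathcal B_n(X_K)$ consists of integral classes, and*
$$r(\mathcal B_n(X_K))=\mathcal L_n(J_K)\cdot H_B(J_K).$$

## 3. Moments of trace-invariant classes

### 3.1. The trace operator

All homomorphisms between powers of $E$ will be given by integer matrices. A *flat* in $E^d$ is a torsion translate of a subgroup $E^s\subset E^d$ defined by a primitive sublattice. An intersection of flats is a finite union of flats. An open subset of $E^d$ is *admissible* if its complement is a finite union of flats.

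Each argument below involves finitely many flats, their intersections, and finitely many torsion sections. Choose $a>1$ congruent to $1$ modulo a sufficiently divisible integer, so that $[a]$ fixes these sections and a torsion section of each of these flats.

For unions of flats $Z'\subset Z$, define an operator $\tau$ on $H(Z\setminus Z')$ by restricting to $Z\setminus[a]^{-1}Z'$ and applying $[a]_*$. Equivalently, $\tau$ is induced by $[a]_*$ on the quotient of the cycle complexes of $Z$ and $Z'$. Hence it commutes with localization sequences. It also commutes with push-forward by homomorphisms, and it is compatible with exterior products.

**Lemma 3.1.** *On $H(Z\setminus Z')$, the operator $\tau$ is killed by a nonzero polynomial with roots in $\{1,a,a^2,\dots\}$.*

*Proof.* For a single flat this follows from §2.1. If $Z=Z_1\cup Z_2$, where $Z_1$ is a flat not contained in $Z_2$, then $Z\setminus Z_2=Z_1\setminus(Z_1\cap Z_2)$ and $\dim(Z_1\cap Z_2)<\dim Z_1$. Use localization and induction on the dimension and the number of components. ∎

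Write $H(U)^{(0)}$ for the generalised $1$-eigenspace of $\tau$. The uniqueness of $f_\beta$ shows that $\tau f_\beta=f_\beta$.

### 3.2. Lifts and moments

Let $U\subset E^d$ be admissible. Let $\mu=(\mu_1,\dots,\mu_m)$ be homomorphisms $\mu_j:E^d\to B_j=E^{d_j}$, each nowhere zero on $U$. The set
$$U_\mu=\Bigl\{(u,b_1,\dots,b_m)\in U\times\prod B_j:\ b_j\ne0,\ b_j\ne\mu_j(u)\Bigr\}$$
is admissible. Let $\partial_j$ be the boundary map along $b_j=\mu_j(u)$. These maps anticommute, being the connecting maps of a $3\times3$ diagram of cycle complexes.

**Lemma 3.2.** *The map $\partial=\partial_1\cdots\partial_m:H(U_\mu)^{(0)}\to H(U)^{(0)}$ is an isomorphism.*

*Proof.* By induction we may assume $m=1$; write $B=B_1$. On $H(U\times B)$ we have $\tau=\tau_U\tau_B$ for the two commuting partial trace operators. Lemma 3.1 over the base $B$ shows that the eigenvalues of $\tau_U$ are powers $a^w$ with $w\geq0$. So $H(U\times B)^{(0)}$ lies in the part of weight zero for $B$. By (W1), push-forward to $U$ identifies it with $H(U)^{(0)}$.

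The localization sequence for the two disjoint sections $0$ and $\mu_1$ therefore becomes
$$\cdots\to H(U_\mu)^{(0)}\to H(U)^{(0)}\oplus H(U)^{(0)}\xrightarrow{\ \mathrm{sum}\ }H(U)^{(0)}\to\cdots.$$
The sum map is surjective, and its kernel projects isomorphically to the second factor. ∎

For $c\in H(U)^{(0)}$, put $c_\mu=\partial^{-1}c$. Let $x\in U(S)$ be a torsion section. The fibre of $U_\mu$ over $x$ is $\prod_j(B_j\setminus\{0,\mu_j(x)\})$. Its cohomology carries commuting trace operators $\tau_j$, one for each factor.

The operator $\tau_j$ is the identity on the cohomology of the locus $b_j\in\{0,\mu_j(x)\}$. Remove these loci one at a time. Localization shows that restriction identifies $H(\prod B_j)^{\mathbf 1}$ with the generalised eigenspace $\tau_1=\dots=\tau_m=a$ of the fibre. Define the *moment*
$$m_{x,\mu}(c)\in H\Bigl(\prod B_j\Bigr)^{\mathbf 1}$$
to be the component in this eigenspace of the restriction of $c_\mu$ to the fibre. It is linear in $c$, and is unchanged if $U$ is shrunk to an admissible set containing $x$.

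**Lemma 3.3.**

(a) *If all the $\mu_j$ are equal, then $m_{x,\mu}(c)$ is alternating under $\mathfrak S_m$.*

(b) *If $\nu_j:B_j\to B_j'$ are homomorphisms with $\nu_j\mu_j$ nowhere zero on $U$, then $m_{x,\nu\mu}(c)=\nu_*m_{x,\mu}(c)$.*

(c) *For homogeneous $c,c'$, we have $m_{(x,x'),(\mu,\mu')}(c\boxtimes c')=\pm\,m_{x,\mu}(c)\boxtimes m_{x',\mu'}(c')$. The sign depends only on the degrees and on the lengths of $\mu,\mu'$.*

*Proof.* We first prove the corresponding statements for the lifts $c_\mu$, using the uniqueness in Lemma 3.2.

Statement (a) follows because the $\partial_j$ anticommute.

For (b), change one factor at a time. Restrict $c_\mu$ to $\nu^{-1}(U_{\nu\mu})$ and push forward. Since $\nu_j$ maps the graph of $\mu_j$ isomorphically onto that of $\nu_j\mu_j$, we have $\partial_j\nu_{j*}=\partial_j$. Hence $\nu_*c_\mu=c_{\nu\mu}$.

Statement (c) follows from the Leibniz rule for boundary maps.

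All three operations commute with restriction to the fibre; in (b) this is base change for schemes smooth over $U$. They also commute with projection to the eigenspace $\tau_1=\dots=\tau_m=a$. ∎

### 3.3. Eisenstein symbols are moments

Let $P=E[N]$ and let $\chi\ne1$ be a character of $P$. For a torsion section $x$, write $\chi^x$ for the divisor $t\mapsto\chi(x+t)$.

**Proposition 3.4.** *Let $U=E\setminus P$ and $\mu=([N],\dots,[N])$, with $k$ entries. If $Nx\ne0$, then*
$$m_{x,\mu}(f_\chi)=\pm\,k!\,N^k\,\mathrm{Eis}^k(\chi^x),$$
*with a sign depending only on $k$.*

*Proof.* For $k=0$ both sides are $f_\chi(x)$. Let $k\ge1$ and $f=f_\chi$.

*Step 1: an explicit lift.* For $u\in U$ consider
$$\Phi_k=\{f(y_1),f(y_2-y_1),\dots,f(y_k-y_{k-1}),f(u-y_k)\},\qquad\Phi_0=f(u).$$
After a unimodular change of coordinates, this is the restriction of an exterior power of $f$. So it is $\tau$-invariant. It is also invariant under translation of each $y_j$ by $P$. It therefore descends, through $b_j=Ny_j$, to a $\tau$-invariant class $\Psi_k$ on
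$$\{u\in U,\ b_1\ne0,\ b_{j+1}\ne b_j,\ b_k\ne Nu\}.$$

The class $\sum_{\sigma\in\mathfrak S_k}\operatorname{sgn}(\sigma)\sigma^*\Psi_k$ is defined on $U_\mu$ minus the diagonals $b_i=b_j$. By Lemma 2.1 it extends uniquely to an alternating class $\widetilde\Psi_k\in H(U_\mu)^{(0)}$.

Only the terms whose last variable is $b_k$ have a residue along $b_k=Nu$. The residue of $\Phi_k$ along $y_k=u$ is $\pm\Phi_{k-1}$, because $f$ has order $\chi(0)=1$ at $0$. Hence $\partial_k\widetilde\Psi_k=\pm\widetilde\Psi_{k-1}$. By induction $\partial\widetilde\Psi_k=\pm f$, so $\widetilde\Psi_k=\pm f_\mu$.

*Step 2: restriction to $u=x$.* Choose a finite subgroup $Q$ containing $P$ and $x$. Restrict $\widetilde\Psi_k$ to $u=x$ and pull back by $[N]$. This gives a class $z\in H((E\setminus Q)^k)$. Since $\chi*\chi=N^2\chi$, formula (2.1) gives
$$\Pi_Qz=k!\,N^{2k}\,\mathrm{Eis}^k(\chi^x).$$

Let $e$ be the projector to the generalised eigenspace $\tau_1=\dots=\tau_k=a$. It commutes with $\Pi_Q$. It also commutes with $[N]^*$, because $a$ is prime to $N$. Thus
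$$ez=\pm[N]^*m_{x,\mu}(f)=\pm N^km_{x,\mu}(f).$$
This class is fixed by $\Pi_Q$, by Lemma 3.3(a). The image of $\Pi_Q$ comes from $H(E^k)^{\mathbf 1}$, so $\Pi_Qz=e\Pi_Qz=\Pi_Qez=ez$. Comparing the two formulas proves the claim. ∎

## 4. The three-term relation

**Theorem 4.1.** *Let $\chi_1,\chi_2,\chi_3$ be distinct characters of $E[N]$, and put $\chi_{ij}=\chi_i/\chi_j$. Let $x_1,x_2,x_3$ be torsion sections with sum zero and $Nx_i\ne0$ for each $i$. Then, in $H^2(S,n)_{\mathbb C}$,*
$$\xi_E(\chi_{13}^{x_1},\chi_{23}^{x_2})+\xi_E(\chi_{21}^{x_2},\chi_{31}^{x_3})+\xi_E(\chi_{32}^{x_3},\chi_{12}^{x_1})=0.$$

*Proof.* Let $T=\{u_1+u_2+u_3=0\}\subset E^3$, so that $T\cong E^2$. Let $U\subset T$ be the set where no $u_i$ lies in $E[N]$. Indices are read modulo 3. Consider the $\tau$-invariant classes in $H^2(U,2)_{\mathbb C}$
$$c_1=\{f_{\chi_{13}}(u_1),f_{\chi_{23}}(u_2)\},\quad c_2=\{f_{\chi_{21}}(u_2),f_{\chi_{31}}(u_3)\},\quad c_3=\{f_{\chi_{32}}(u_3),f_{\chi_{12}}(u_1)\}.$$

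*Step 1: $c_1+c_2+c_3=0$.* Translations by $T[N]$ act on each $c_i$ through the same nontrivial character $\chi_1(t_1)\chi_2(t_2)\chi_3(t_3)$. Along $u_1=0$ the residue of the sum is, up to sign,
$$f_{\chi_{23}}(u_2)-f_{\chi_{32}}(-u_2)=0.$$
By cyclic symmetry and translation, all residues vanish. So the sum extends to $T\setminus T[N]$, and then to $T$, because $H^{-1}(T[N],0)=0$. Translations by $T[N]$ act trivially on $H(T)$ by (W2). Hence the sum is zero.

*Step 2: taking moments.* Put $x=(x_1,x_2,x_3)\in U(S)$. Let $m(c)\in H(T^{2k})^{\mathbf 1}$ be the moment at $x$ for $2k$ copies of $[N]:T\to T$. Let $\Delta:E^k\to E^k\times E^k$ be the diagonal. For homomorphisms $\nu_1,\dots,\nu_{2k}:T\to E$, put
$$\kappa(c;\nu_1,\dots,\nu_{2k})=\varpi_*\Delta^*(\nu_1\times\dots\times\nu_{2k})_*\,m(c).$$

This is multilinear in the $\nu_j$ by (W3). It changes sign when $\nu_j$ and $\nu_{j+k}$ are exchanged, because $m(c)$ is alternating and the transposition $(j,j+k)$ fixes $\Delta$. So it depends only on the elements $\nu_j\wedge\nu_{j+k}$. Since $u_1\wedge u_2=u_2\wedge u_3=u_3\wedge u_1$, the linear map
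$$\kappa(c)=\kappa(c;\underbrace{u_i,\dots,u_i}_k,\underbrace{u_{i+1},\dots,u_{i+1}}_k)$$
does not depend on $i$.

Compute $\kappa(c_i)$ using the index $i$. In the coordinates $(u_i,u_{i+1})$, the class $c_i$ is an exterior product. By Lemma 3.3(b), (c) and Proposition 3.4, $\kappa(c_i)$ is $\pm(k!\,N^k)^2$ times the $i$-th term of the asserted relation. The sign is independent of $i$. Now apply $\kappa$ to Step 1. ∎

## 5. Multiplicity one

**Theorem 5.1.** *Each cuspidal representation occurs at most once in $\mathrm{pr}(\mathcal Q_n)_{\mathbb C}$.*

### 5.1. Adelic Beilinson elements

Let $V=\mathbb A_f^2$, viewed as row vectors. Each lattice $\Lambda\subset V$ determines an elliptic curve $E_\Lambda$ over the tower $Y$, isogenous to the universal one, with torsion group $V/\Lambda$. We normalise the action of $G$ so that $g^*E_{\Lambda g}=E_\Lambda$, with the torsion point $vg$ pulling back to $v$.

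Let $\mathcal S=\mathcal S(V)\otimes\mathcal S(V)$ be the space of complex Schwartz functions on $2\times2$ matrices, the two factors corresponding to the two rows. It has commuting actions of $G$:
$$\mathsf R(g)\phi(w)=|\det g|^{-k}\phi(wg),\qquad\mathsf L(g)\phi(w)=|\det g|^{k}\phi(g^{-1}w).$$

Let $\mathcal S^0\subset\mathcal S(V)$ consist of the functions with $\phi(0)=0$ and $\int\phi=0$. For $\phi,\phi'\in\mathcal S^0$, choose a lattice $\Lambda$ under which both are invariant, regard them as divisors on $E_\Lambda$, and put
$$\Xi(\phi\otimes\phi')=\operatorname{vol}(\Lambda)^{-k}\,\mathrm{pr}\,\xi_{E_\Lambda}(\phi,\phi')\in H^2(X,n)_{\mathbb C}.$$
By (2.3) this is independent of $\Lambda$. By construction, $\Xi$ is equivariant for $\mathsf R$.

The image of $\Xi$ is $\mathrm{pr}(\mathcal Q_n)_{\mathbb C}$. For $k\ge1$, the condition $\phi(0)=0$ costs nothing, because $\mathrm{Eis}^k(\beta-\beta\circ[2])=(1-2^{-k})\mathrm{Eis}^k(\beta)$. For $k=0$, the span of the $\mathrm{Eis}^0(\beta)$ contains the Siegel units [Ka, §1]. These span $\mathcal O(Y)^\times\otimes\mathbb Q$ modulo constants [KL], and $\mathrm{pr}$ kills symbols with a constant entry.

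Put $s=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$ and $\omega=\begin{pmatrix}0&1\\-1&-1\end{pmatrix}$. For diagonal $t\in\mathrm{GL}_2(\mathbb Q)$, formulas (2.2) and (2.3) give
$$\Xi\circ\mathsf L(t)=\operatorname{sgn}(\det t)^k\,\Xi,\qquad\Xi\circ\mathsf L(s)=-\Xi.\tag{5.1}$$

### 5.2. A local lemma

Fix a cuspidal representation $\pi=\otimes'\pi_\ell$. Let $G_\ell=\mathrm{GL}_2(\mathbb Q_\ell)$ and $\mathcal S_\ell=\mathcal S(M_2(\mathbb Q_\ell))$. Define the Fourier transform using the pairing $\operatorname{tr}(w\,{}^ty)$ and an unramified additive character.

Let $\mathcal S_\ell^\circ\subset\mathcal S_\ell$ consist of the functions supported in $G_\ell$. Let $\mathcal S_\ell^\wedge$ consist of those whose Fourier transform is supported in $G_\ell$. Under $(\mathsf L,\mathsf R)$, both are isomorphic to the regular representation $C_c^\infty(G_\ell)$. The isomorphisms send $\phi$ to
$$h\mapsto|\det h|^{-k}\phi(h)\qquad\text{and}\qquad h\mapsto|\det h|^{-k-2}\hat\phi({}^th^{-1})$$
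respectively.

**Lemma 5.2.** *Under $\mathsf R$, the representation $\pi_\ell$ is not a subquotient of $\mathcal S_\ell/\mathcal S_\ell^\wedge$. If $\pi_\ell$ is unramified, it is not a subquotient of $\mathcal S_\ell/\mathcal S_\ell^\circ$ either.*

*Proof.* The quotient $\mathcal S_\ell/\mathcal S_\ell^\circ$ is the space of Schwartz functions on singular matrices. As a right $G_\ell$-space, the set of rank one matrices is $\mathbb P^1(\mathbb Q_\ell)\times(\mathbb Q_\ell^2\setminus0)$, with trivial action on the first factor. So the quotient is an extension of a character by a direct sum of copies of
$$|\det|^{-k}\otimes C_c^\infty(\mathbb Q_\ell^2\setminus0)\cong\operatorname{Ind}\bigl(|\cdot|^{-k-1/2}\otimes C_c^\infty(\mathbb Q_\ell^\times)\bigr).$$
Here $\operatorname{Ind}$ is normalised induction from the upper triangular subgroup.

The Fourier transform of $\mathsf R(g)\phi$ is $|\det g|^{-k-2}\hat\phi(y\,{}^tg^{-1})$. So the same description holds for $\mathcal S_\ell/\mathcal S_\ell^\wedge$, with $\operatorname{Ind}\bigl(C_c^\infty(\mathbb Q_\ell^\times)\otimes|\cdot|^{-k-3/2}\bigr)$ in place of the representation above.

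These induced representations have no supercuspidal subquotients. By the computation of their Jacquet modules [BZ], each irreducible subquotient is a constituent of a principal series $\operatorname{Ind}(\eta_1\otimes\eta_2)$ in which one $\eta_i$ is $|\cdot|^{-k-1/2}$, respectively $|\cdot|^{-k-3/2}$.

On the other hand, $\pi_\ell$ is unitary and infinite-dimensional. If it is a constituent of $\operatorname{Ind}(\eta_1\otimes\eta_2)$, then $|\eta_i|=|\cdot|^{\sigma_i}$ with $|\sigma_i|\le\frac12$. The inequality is strict if $\pi_\ell$ is unramified. Both assertions follow. ∎

Choose distinct primes $p,q$ at which $\pi$ is unramified, and put
$$\mathcal S'=\mathcal S_p^\circ\otimes\mathcal S_q^\wedge\otimes{\bigotimes_{\ell\ne p,q}}'\mathcal S_\ell .$$
This space is stable under $\mathsf L$ and $\mathsf R$. It lies in $\mathcal S^0\otimes\mathcal S^0$: the condition at $p$ gives vanishing when a row is zero, and the condition at $q$ gives vanishing of the integral over either row.

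**Lemma 5.3.**

(a) *Under $\mathsf R$, $\pi$ is not a subquotient of $\mathcal S/\mathcal S'$.*

(b) *Let $\Theta=(\mathcal S'\otimes\pi^\vee)_G$ be the coinvariants for $\mathsf R$. Under $\mathsf L$, the space $\Theta$ is zero or isomorphic to $\pi^\vee$.*

(c) *On $\mathcal S'$ we have $\Xi\circ(1+\mathsf L(\omega)+\mathsf L(\omega)^2)=0$.*

*Proof.* (a) The quotient embeds in the direct sum of $(\mathcal S_p/\mathcal S_p^\circ)\otimes\bigotimes'_{\ell\ne p}\mathcal S_\ell$ and $(\mathcal S_q/\mathcal S_q^\wedge)\otimes\bigotimes'_{\ell\ne q}\mathcal S_\ell$. Apply Lemma 5.2 at $p$ to the first summand and at $q$ to the second.

(b) We have $(C_c^\infty(G_\ell)\otimes\pi_\ell^\vee)_{G_\ell}\cong\pi_\ell^\vee$. By Lemma 5.2 and right exactness of coinvariants, $(\mathcal S_\ell\otimes\pi_\ell^\vee)_{G_\ell}$ is a quotient of $(\mathcal S_\ell^\wedge\otimes\pi_\ell^\vee)_{G_\ell}$. So at every prime, the local space of coinvariants is zero or $\pi_\ell^\vee$. The space $\Theta$ is a quotient of the restricted tensor product of these spaces, taken with respect to (possibly zero) spherical vectors. That product is zero or $\pi^\vee$.

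(c) Take a pure tensor in $\mathcal S'$. At each $\ell\ne q$, write the local factor as a combination of characteristic functions of cosets of $\ell^{e_\ell}M_2(\mathbb Z_\ell)$. At $q$, do the same for its Fourier transform. At $p$ and $q$ these cosets consist of invertible matrices. On such a coset, neither row can vanish, nor can their sum or difference.

Hence $\mathcal S'$ is spanned by functions
$$(u,v)\mapsto\chi_1(x_1+u)\,\chi_2(x_2+v)$$
with the following properties:

- $\chi_1,\chi_2$ are characters of a lattice $\Lambda_0\subset V$, extended by zero;
- the characters $\chi_1,\chi_2,1$ are distinct, by the condition at $q$;
- none of $x_1,x_2,x_1+x_2$ lies in $\Lambda_0$, by the condition at $p$.

Choose $N$ so that $\chi_1,\chi_2$ are trivial on $\Lambda=N\Lambda_0$. Then $\Lambda_0/\Lambda=E_\Lambda[N]$. The required identity is Theorem 4.1 for $E_\Lambda$, with $\chi_3=1$ and $x_3=-x_1-x_2$. ∎

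### 5.3. Modular symbols

**Lemma 5.4.** *The space of linear forms $\lambda$ on $\pi^\vee$ satisfying*
$$\lambda\circ t=\operatorname{sgn}(\det t)^k\lambda,\qquad\lambda\circ s=-\lambda,\qquad\lambda\circ(1+\omega+\omega^2)=0,$$
*for all diagonal $t\in\mathrm{GL}_2(\mathbb Q)$, has dimension at most one.*

*Proof.* Let $v\in(\pi^\vee)^K$. For distinct $\alpha,\alpha'\in\mathbb P^1(\mathbb Q)$, choose $\gamma\in\mathrm{GL}_2^+(\mathbb Q)$ with $\gamma(0,\infty)=(\alpha,\alpha')$. Put
$$\varphi_v(\alpha,\alpha';g)=\lambda(\gamma^{-1}gv)\qquad(g\in G/K).$$
The first relation makes this independent of $\gamma$. The second makes it antisymmetric in $\alpha,\alpha'$. The third says that its sum around the triangle $\gamma(0,\infty,-1)$ is zero. Up to orientation, every triangle has this form.

So $\varphi_v$ is a $\mathrm{GL}_2^+(\mathbb Q)$-equivariant homomorphism from $\mathrm{Div}^0(\mathbb P^1(\mathbb Q))$ to functions on $G/K$. The space of such homomorphisms is canonically $H^1_c(Y_K(\mathbb C),\mathbb C)$ [AS, Proposition 4.2]. The matrix $\operatorname{diag}(-1,1)$ induces an antiholomorphic involution of the tower, commuting with $G$. By the first relation, $\varphi_v$ lies in its $(-1)^k$-eigenspace. Since $\lambda(v)=\varphi_v(0,\infty;1)$, our space of linear forms embeds in
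$$\operatorname{Hom}_G\bigl(\pi^\vee,H^1_c(Y(\mathbb C),\mathbb C)^{(-1)^k}\bigr).$$

The kernel of $H^1_c(Y(\mathbb C),\mathbb C)\to H^1(X(\mathbb C),\mathbb C)$ is a quotient of the space of functions on the cusps. That space is a sum of principal series with exponents $\pm\frac12$. As in Lemma 5.2, $\pi_p^\vee$ is not a subquotient of it.

Finally, each eigenspace of the involution on $H^1(X(\mathbb C),\mathbb C)$ is isomorphic to the space of holomorphic differentials, which is multiplicity-free. ∎

*Proof of Theorem 5.1.* The representation $\mathcal P=\mathrm{pr}(\mathcal Q_n)_{\mathbb C}$ is semisimple by Lemma 2.2. Consider the map
$$\operatorname{Hom}_G(\mathcal P,\pi)\longrightarrow\operatorname{Hom}_G(\mathcal S',\pi)=\Theta^*,\qquad h\mapsto h\circ\Xi|_{\mathcal S'}.$$
It is injective, by Lemma 5.3(a) and the surjectivity of $\Xi$ onto $\mathcal P$. By (5.1) and Lemma 5.3(c), its image consists of linear forms satisfying the three relations of Lemma 5.4. By Lemma 5.3(b) and Lemma 5.4, this image has dimension at most one. ∎

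## 6. Proofs of the main theorems

*Proof of Theorem A.* Let $g=\dim J_K=\dim H_B(J_K)$. Since $\mathcal B_n\subset\mathrm{pr}(\mathcal Q_n)$, Theorem 5.1 gives
$$\dim_{\mathbb Q}\mathcal B_n(X_K)\le\dim_{\mathbb Q}\mathrm{pr}(\mathcal Q_n)^K\le\sum_{\pi\text{ cuspidal}}\dim\pi^K=g.$$
By Theorem 2.3, $r$ maps $\mathcal B_n(X_K)\otimes\mathbb R$ onto a real vector space of dimension $g$. So this map is an isomorphism. The argument also shows that $\mathcal B_n=\mathrm{pr}(\mathcal Q_n)$. ∎

*Proof of Theorem B.*

*Step 1: all morphisms $h^1(X_K)\to h^1(X_{K'})$ preserve Beilinson's subspaces.* Both motives are direct summands of $h^1(X_{K\cap K'})$, compatibly with these subspaces. So we may assume $K=K'$.

We follow the argument of [Br2]. The étale $H^1$ of $X_K$ is $\bigoplus_\pi\pi^K\otimes V_\pi$. The Galois representations $V_\pi$ are irreducible, also in the CM case [Ri], and pairwise non-isomorphic. The commutant of the Galois action is therefore $\prod_\pi\operatorname{End}(\pi^K)$, which is the image of the complex Hecke algebra. Since $\operatorname{End}(h^1(X_K))\otimes\mathbb C$ embeds in this commutant, every endomorphism of $h^1(X_K)$ is a Hecke operator. These preserve $\mathcal B_n(X_K)$.

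Thus $\mathcal B_n(J_K)=\mathcal B_n(X_K)$. By Theorems A and 2.3, Theorem B holds for $J_K$.

*Step 2: reduction to $\mathbb Q$.* Let $B=\operatorname{Res}_{F/\mathbb Q}A$. The maps $B_F\to A$ and $B_F\to B$ induce a morphism $h^1(A)\to h^1(B)$ of Chow motives over $\mathbb Q$. Over $\overline{\mathbb Q}$ it becomes the isomorphism $\bigoplus_\sigma h^1(A^\sigma)\cong h^1(\prod_\sigma A^\sigma)$. So it is an isomorphism, and we may replace $A$ by $B$.

*Step 3: conclusion.* Write $B\sim B'\times B''$, where $B'$ is an isogeny factor of a power of some $J_K$, and $\operatorname{Hom}(B'',J_{K'})=0$ for all $K'$.

The construction $\mathcal B_n$ is an additive functor on the isogeny category, and $\mathcal B_n(B'')=0$. The regulator and the integral subspaces [Sc2] are functorial. Multiplication by $\mathcal L_n$ also commutes with homomorphisms, since its scalar on each isotypic component depends only on the Galois representation.

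Therefore integrality, bijectivity of the regulator, and the formula $r(\mathcal B_n)=\mathcal L_n\cdot H_B$ pass from $J_K$ to its powers and to their direct factors. They hold in particular for $B'$. This proves (1), and shows that the regulator on $\mathcal B_n(B)\otimes\mathbb R$ is surjective exactly when $B''=0$.

It remains to see that $B''=0$ if and only if $A$ is strongly modular; compare [GQ, Proposition 2.4]. If $B''=0$, the étale $H^1$ of $B$ is a sum of representations $V_\pi$, so $L(A/F,s)=L(B/\mathbb Q,s)$ is a product of $L$-functions of newforms. Conversely, such a factorisation implies, by Chebotarev's theorem and semisimplicity, that the étale $H^1$ of $B$ is a sum of representations $V_\pi$. Faltings' theorem [Fa] then gives a nonzero homomorphism from each simple factor of $B$ to some $J_K$. So $B''=0$.

This proves (2) and the formula in (3). The assertion on the order of vanishing follows because the $L$-function of each weight 2 newform has a simple zero at $s=2-n$. ∎
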